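# Ihara's question on the pro-$p$ fundamental group of $\mathbb P^1\setminus\{0,1,\infty\}$, for every prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p$, we prove that the outer Galois action on the pro-$p$ fundamental group of $\mathbb P^1\setminus\{0,1,\infty\}$ cuts out the maximal pro-$p$ extension of $\mathbb Q(\mu_{p^\infty})$ unramified outside $p$. This was known for odd regular primes. Along the way we prove the McCallum–Sharifi conjecture on cup products of cyclotomic units. Neither Vandiver's nor Greenberg's conjecture is assumed.

## 1. Introduction

Put $K_n=\mathbb Q(\mu_{p^n})$, $K=K_1$ and $K_\infty=\bigcup K_n$. Let $\Omega$ be the maximal pro-$p$ extension of $K_\infty$ unramified outside $p$. Let $\Omega^*$ be the fixed field of the kernel of
$$G_{\mathbb Q}\longrightarrow \operatorname{Out}\pi_1^{(p)}\big(\mathbb P^1_{\overline{\mathbb Q}}\setminus\{0,1,\infty\}\big).$$
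Ihara proved that $K_\infty\subset\Omega^*\subset\Omega$ and asked whether $\Omega^*=\Omega$ ([Ih]; [AI, p. 272]).

**Theorem A.** *For every prime $p$, we have $\Omega^*=\Omega$.*

The best previous result covers odd regular $p$. Sharifi [S1] deduced it from the Deligne–Ihara conjecture, since proved by Hain–Matsumoto [HM] and Brown [Br]; see [Is] for a recent account. His proof uses the freeness of $\operatorname{Gal}(\Omega/K)$, which fails for irregular $p$. To my knowledge, the answer was not known for any irregular prime.

By [AI], Theorem A says that $\Omega$, which contains the $p$-class field tower of $K$, is generated by higher circular $p$-units.

The proof requires a second new result.

**Theorem B.** *Let $p$ be odd. The plus parts of the symbols $\{1-\zeta_p^a,1-\zeta_p^b\}$, with $p\nmid ab$, span*
$$\big(K_2(\mathbb Z[\zeta_p,1/p])/p\big)^+\cong H^2\big(\mathbb Z[\zeta_p,1/p],\mu_p^{\otimes2}\big)^+.$$

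This is the surjectivity conjecture of McCallum and Sharifi [MS], recorded as open in [S3]. It was known for $p<1000$ [S2]. Fukaya–Kato [FK] and Wake–Wang-Erickson [WW] proved versions of it under hypotheses on $p$-adic $L$-functions or under Greenberg's conjecture.

**Method.** Sakugawa and Seki [SS] treat étale polylogarithms, which are coefficients of the Galois action on $\pi_1$, as Kummer classes of explicit units modulo $p$. They then test these classes by restricting to a decomposition group at $p$ and taking the $p$-adic logarithm. We use both steps, though not their explicit congruence.

In §§2–3 we identify the obstruction to Theorem A with a module of cocycles that vanish on a decomposition group. In §4, cup products of mod $p$ étale polylogarithms show that these cocycles factor through $\operatorname{Gal}(\Omega^*/K_\infty)$. In §5, the local logarithm test, applied to units of auxiliary fields, shows that they vanish. Section 6 proves Theorem B and is independent of §§2–5.

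## 2. Mixed Tate representations

Write $\mathcal G=\operatorname{Gal}(\Omega/\mathbb Q)$, $G=\operatorname{Gal}(\Omega/K_\infty)$, $\Gamma=\mathcal G/G$ and $\Lambda=\mathbb Z_p[[\Gamma]]$. Let $\chi$ be the cyclotomic character and $\omega$ its reduction modulo $p$. Subgroups are closed, and all (co)homology is continuous. We use three known results.

**(I)** (Iwasawa, Ferrero–Washington; see [NSW, Ch. X–XI].) The group $G$ is free pro-$p$, and $G^{\rm ab}$ is finitely generated over $\Lambda$. For odd $p$, both $(G^{\rm ab})^+$ and the unramified Iwasawa module of $K_\infty$ are finitely generated over $\mathbb Z_p$. The $p$-primary cohomology of $\operatorname{Gal}(\Omega/K_n)$ is then the étale cohomology of $\mathbb Z[\mu_{p^n},1/p]$.

**(II)** (Soulé; see [So], [HM].) For $m\ge2$, the space $H^1(\mathcal G,\mathbb Q_p(m))$ has dimension $1$ if $m$ is odd and $0$ if $m$ is even.

**(III)** ([Ih], [HM], [Br].) The group $\operatorname{Gal}(\Omega^*/K_\infty)$ has a central filtration $(\mathrm{Fil}^m)_{m\ge1}$ whose $m$-th graded piece is a finite sum of copies of $\mathbb Z_p(m)$. The graded Lie algebra, tensored with $\mathbb Q_p$, is free on one generator in each odd degree $m\ge3$.

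Fix $m_0\ge3$ and $\gamma\in\mathcal G$ with $\chi(\gamma)$ of infinite order. Let
$$\mathcal F=\mathbb Q_p\langle\langle e_m: m\ge m_0,\ m\text{ odd}\rangle\rangle,$$
where $e_m$ is primitive of weight $m$. Let $\Gamma$ act by $\chi^w$ in weight $w$, and let $U\subset\mathcal F^\times$ be the group of group-like elements.

**Lemma 2.1.** *There is a homomorphism $\rho:\mathcal G\to U\rtimes\Gamma$ over $\Gamma$ that factors through $\operatorname{Gal}(\Omega^*/\mathbb Q)$ and satisfies $\rho(\gamma)\in\Gamma$. The coefficient $\kappa_m:G\to\mathbb Q_p$ of each $e_m$ is nonzero.*

*Proof.* Let $\tilde U$ be the inverse limit of the $p$-adic Malcev completions of the groups $\mathrm{Fil}^1/\mathrm{Fil}^n$. Push $\operatorname{Gal}(\Omega^*/\mathbb Q)$ out along $\mathrm{Fil}^1\to\tilde U$. The eigenspaces of $\gamma$ split the filtration on $\operatorname{Lie}\tilde U$ and identify it with the completed free Lie algebra of (III). Since $\gamma-1$ is invertible on each graded piece, the centralizer of $\gamma$ is a complement to $\tilde U$. Now kill the generators of weight less than $m_0$. The image of $G$ is Zariski dense, so $\kappa_m\ne0$. ∎

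Put $N=\ker\rho$, $\bar G=G/N$ and $A=\mathbb Z_p[[\bar G]]$. **We will prove that $N=1$**, which implies Theorem A. The group $\bar G\subset U$ is torsion-free.

A *graded module* will mean a finite-dimensional $\mathbb Z$-graded $\mathcal F$-module, regarded as a representation of $\mathcal G/N$. Graded modules are closed under sums, tensor products, duals and Tate twists. Their matrix coefficients form an algebra that separates the points of $\mathcal G/N$. By the $p$-adic Stone–Weierstrass theorem, this algebra is dense in $C(\mathcal G/N,\mathbb Q_p)$. This has two consequences.

* The map $A\to\mathcal F$ is injective, since a measure that kills a dense space of functions is zero.
* Every finite $\mathbb Z_p[\mathcal G/N]$-module is a subquotient of a lattice in a graded module. Indeed, it embeds in a power of $C(\mathcal G/N,\mathbb Z/p^j)$, and every such function is the reduction of a $\mathbb Z_p$-valued matrix coefficient.

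**Proposition 2.2.** *For every finite $\mathbb Z_p[\mathcal G/N]$-module $V$, the image of $H_1(N,V)\to H_1(G,V)$ is finite.*

*Proof.* First let $V$ be a lattice in a graded module, and put $V'=\operatorname{Hom}(V,\mathbb Q_p(m))$. For large $m$, all weights of $V'$ are at least $m_0$.

Choose $v_j\in V'$ of weight $j$ for each odd $j$. The rule $e_j\cdot1=v_j$ makes $V'\oplus\mathbb Q_p\cdot1$ a graded module. It thus gives a class in $H^1(\mathcal G,V')$, linear in $(v_j)$. If the class is zero, then $G$ fixes the weight zero vector $1$. Since $\kappa_j\neq0$, induction on $j$ then gives $v_j=0$ for all $j$.

By (II) and dévissage, $\dim H^1(\mathcal G,V')$ is at most the dimension of the odd-weight part of $V'$. So every class arises in this way, and every class is trivial on $N$.

Now $H^1(\mathcal G,V')$ surjects onto $\operatorname{Hom}_\Gamma(H_1(G,V),\mathbb Q_p(m))$. Hence, for all large $m$, all these homomorphisms kill the image of $H_1(N,V)$. That image therefore lies in the torsion submodule of the finitely generated $\Lambda$-module $H_1(G,V)$. As $G$ is free, $H_1(G,V)$ has no $p$-torsion. So the image is finitely generated over $\mathbb Z_p$.

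This property passes to quotients of $V$, because $N$ acts trivially. It passes to submodules, because $H_1(G,-)$ is left exact. The proposition follows. ∎

**Proof of Theorem A for $p=2$.** The group $\operatorname{Gal}(\Omega/\mathbb Q(i))$ is free pro-$2$ of rank two, since $\mathbb Q(i)$ has class number one and one prime above $2$ [NSW, Ch. X]. Put $\Lambda'=\mathbb Z_2[[\operatorname{Gal}(K_\infty/\mathbb Q(i))]]$. For finite $V$, Shapiro's lemma embeds $H_1(G,V)$ in $(V\otimes\Lambda')^2$, which has no nonzero finite $\Lambda'$-submodule.

So the maps of Proposition 2.2 are zero. In the limit, the injection $N^{\rm ab}/2\to H_1(G,\mathbb F_2[[\mathcal G/N]])$, $n\mapsto n\otimes1$, is zero. Hence $N=1$. ∎

From now on $p$ is odd.

## 3. Cocycles vanishing on a decomposition group

Fix a decomposition group $\mathcal D\subset\mathcal G$ at $p$, and put $D=\mathcal D\cap G$. Choose $\gamma\in\mathcal D$ lifting a generator of $\Gamma$. It generates a complement to $G$, which we identify with $\Gamma$. Thus $\mathcal G=G\rtimes\Gamma$ and $\mathcal D=D\rtimes\Gamma$.

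We let $G$ act on $A$ and $\mathcal F$ by left multiplication. We let $\Gamma$ act on $A$ by conjugation and on $\mathcal F$ by weights.

For a $\mathcal G$-module $V$, define the $\Gamma$-module
$$Z(V)=\{\text{cocycles }\delta:G\to V\text{ with }\delta|_D=0\}.$$
The functor $Z$ is left exact and commutes with inverse limits. By (I), $Z(\mathbb F_p)$ is finite. So $Z(V)$ is finitely generated over $\mathbb Z_p$ whenever $V$ is.

We now fix $m_0$ so large that
$$\chi(\gamma)^w\ne\alpha/\alpha',\qquad \chi(\gamma)^{w-1}\ne\alpha\alpha'\qquad(w\ge m_0)\tag{1}$$
for all eigenvalues $\alpha,\alpha'$ of $\gamma$ on $Z(\mathbb Q_p)$.

**Proposition 3.1.** *For each compact $\mathbb Z_p[[\mathcal G]]$-module $V$, there is a $\Gamma$-equivariant injection*
$$\iota:Z(V)\to H_1(G,V)(-1),$$
*natural for $G$-homomorphisms. For $V=A$ it is an isomorphism $Z(A)\cong N^{\rm ab}(-1)$.*

*Proof.* Let $V$ be finite, and put $\Gamma_n=\operatorname{Gal}(K_\infty/K_n)$. Write $H^i_c$ for compactly supported cohomology of rings of $p$-integers. There is only one prime above $p$ in $K_\infty$, so $H^0_c(K_\infty,V)=0$ and $H^1_c(K_\infty,V)=Z(V)$. Hochschild–Serre gives exact sequences
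$$0\to Z(V)_{\Gamma_n}\to H^2_c(K_n,V)\to H^2_c(K_\infty,V)^{\Gamma_n}.$$
By Poitou–Tate duality, the middle term is $H_1(\operatorname{Gal}(\Omega/K_n),V(-1))$.

Pass to the limit under corestriction. With compatible generators of the $\Gamma_n$, the transition maps are projections on the left and norms on the right. We obtain
$$0\to Z(V)\xrightarrow{\ \iota\ }H_1(G,V)(-1)\to\varprojlim H^2_c(K_\infty,V)^{\Gamma_n}.$$
An element $(x_n)$ on the right that is fixed by $\Gamma_{n_0}$ satisfies $x_n=p^jx_{n+j}$ for $n\ge n_0$, so it is zero. Thus the image of $\iota$ contains every finite $\Lambda$-submodule.

A $G$-homomorphism of finite modules is $\Gamma_n$-equivariant for large $n$, which gives naturality. Inverse limits give $\iota$ for compact $V$.

Finally, $H_1(G,A)=N^{\rm ab}$ by Shapiro's lemma. For every finite quotient $V$ of $A$, the image of $N^{\rm ab}$ in $H_1(G,V)$ is finite by Proposition 2.2, so it lies in $\iota Z(V)$. Passing to the limit proves surjectivity. ∎

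It remains to prove that $Z(A)=0$.

## 4. The cocycles vanish on $N$

Let $B\subset Z(\mathbb Q_p)$ be the space of constant terms of elements of $Z(\mathcal F)$. Let $P$ be the characteristic polynomial of $\gamma$ on $Z(\mathbb Q_p)$. By (1) and the weight filtration, $P(\gamma)$ is invertible on the kernel of $Z(\mathcal F)\to B$. So $\tilde B=\ker P(\gamma)\subset Z(\mathcal F)$ is $\Gamma$-stable and maps isomorphically onto $B$.

**Lemma 4.1.** *We have $B^-=0$.*

*Proof.* For odd $i$, let $\bar c_i\in H^1(\mathcal G,\mathbb F_p(i))$ correspond to the Kummer class of
$$\prod_{a=1}^{p-1}(1-\zeta_p^a)^{a^{i-1}}.$$
Up to normalization, these are the mod $p$ étale polylogarithms of [SS] at $z=1$. Twisting the norm-compatible system $(1-\zeta_{p^n})_n$ lifts $\bar c_i$ to an integral class $c(\eta')$, for every $p$-adic character $\eta'$ of $\Gamma$ that reduces to $\omega^i$. By Theorem B, the products $\bar c_i\cup\bar c_{k-i}$ span $H^2(\mathcal G,\mathbb F_p(k))$ for each even $k$.

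Suppose that $B^-\ne0$. Over a finite extension $E/\mathbb Q_p$, choose a $\Gamma$-eigenvector in $\tilde B^-$. It extends to a cocycle $\delta:\mathcal G\to\mathcal F\otimes E(\eta)$ vanishing on $\mathcal D$, for some odd character $\eta$. Scale $\delta$ so that its constant term $b\in H^1_c(\mathbb Q,\mathcal O_E(\eta))$ has nonzero reduction.

The quotient $\mathbb Q_p\oplus\mathbb Q_pe_m$ of $\mathcal F$ is an extension with class $\kappa_m$, and $\delta$ lifts $b$ to its twist by $\eta$. So $\kappa_m\cup b=0$ in $H^2_c(\mathbb Q,E(\eta\chi^m))$. By (II), $c(\chi^m)$ is a $\mathbb Q_p$-multiple of $\kappa_m$. Therefore
$$c(\chi^{1-m}\eta^{-1})\cup c(\chi^m)\cup b=0\quad\text{in }H^3_c(\mathbb Q,\mathcal O_E(1))=\mathcal O_E$$
for every odd $m\ge m_0$. These $m$ cover all odd classes modulo $p-1$. So the reduction of $b$ pairs trivially with a spanning set of its Poitou–Tate dual. This is a contradiction. ∎

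**Proposition 4.2.** *Every element of $Z(A)$ vanishes on $N$.*

*Proof.* Fix $n$, and let $V$ be the quotient of $\mathcal F$ by the terms of weight at least $n$.

The space $Z(\mathcal F)$ is a right $\mathcal F$-module. We argue as in Cohn's theory of free ideal rings. An element with zero constant term is uniquely of the form $\sum_m\delta_me_m$, and each $\delta_m$ again lies in $Z(\mathcal F)$. Repeating this, every element of $Z(\mathcal F)$ has the same image in $Z(V)$ as a finite sum $\sum\delta_ix_i$, with $\delta_i\in\tilde B$ and $x_i\in\mathcal F$.

Let $x\mapsto x^*$ be the antipode. Since $\rho(g)^*=\rho(g)^{-1}$, the rule $x\otimes y\mapsto x^*y$ defines a map $\mu:H_0(G,V\otimes V)\to V$. Define a $\Gamma$-equivariant pairing on $Z(\mathcal F)$ by
$$[\delta,\delta']=\mu\big(\iota(\delta)\cap\delta'\big)\in V(-1).$$
By naturality, $[\delta x,\delta'y]=x^*[\delta,\delta']y$.

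On $\tilde B\otimes\tilde B$, the components of positive weight vanish by (1). The component of weight zero also vanishes: the element $-1\in\Gamma$ acts trivially on $\tilde B\otimes\tilde B$ by Lemma 4.1, and by $-1$ on $\mathbb Q_p(-1)$. So the whole pairing is zero.

Let $g\in N$. By Proposition 3.1, its class is $\iota(\delta_g)$ for some $\delta_g\in Z(A)$. For any $\delta\in Z(A)$, we get $0=[\delta_g,\delta]=\pm\delta(g)$ in $V$. As $n$ is arbitrary and $A\to\mathcal F$ is injective, $\delta(g)=0$. ∎

*Remark.* This proof needs only that $B$ has a single parity. If $p$ satisfies Vandiver's conjecture, then $B=B^-$ automatically. For those primes, Theorem A does not depend on §6.

## 5. The local logarithm test

**Proposition 5.1.** *We have $Z(A)=0$.*

*Proof.* Suppose not. Put
$$G_1=\{g\in G:\delta(g)=0\text{ for all }\delta\in Z(A)\}.$$
This subgroup is normalized by $\Gamma$. It contains $D$, and it contains $N$ by Proposition 4.2. Put $\mathcal G_1=G_1\Gamma\supset\mathcal D$.

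*Step 1: an auxiliary field.* Suppose that $\mathcal G_1$ contains all complex conjugations. Let $C\subset G_1$ be the intersection of $G$ with the normal subgroup they generate. For a complex conjugation $\varsigma$ and $g\in G$, we have $\kappa_m(\varsigma g\varsigma^{-1}g^{-1})=-2\kappa_m(g)$. So $C$ has infinite image in $\bar G$.

For $x\in C$, $g\in G$ and $\delta\in Z(A)$,
$$x\delta(g)=\delta(xg)=\delta(g\cdot g^{-1}xg)=\delta(g).$$
A $\mathbb Z_p$-valued measure invariant under an infinite pro-$p$ subgroup is zero, as its values are divisible by every power of $p$. So $Z(A)=0$, contrary to our assumption.

Hence some open subgroup $\mathcal G_2\supset\mathcal G_1$ omits a complex conjugation. Its fixed field $F$ has a complex place, and has a place $v\mid p$ with $F_v=\mathbb Q_p$. Put $G_2=\mathcal G_2\cap G$ and $\bar G_2=G_2/N$.

*Step 2: the maps $D^{\rm ab}\to\bar G_2^{\rm ab}$ and $D^{\rm ab}\to\bar G^{\rm ab}$ have the same kernel.* This step is modelled on Stallings's theory of ends. By compactness, there are finitely many $\delta_1,\dots,\delta_r\in Z(A)$ whose common zeros lie in $G_2$. Let $\bar G$ act affinely on $W=A^r$ by
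$$g*w=gw+(\delta_i(g))_i.$$
The stabilizer of $0$ contains the image of $D$ and is contained in $\bar G_2$.

Let $J$ be the augmentation ideal of the completed group algebra $\mathbb Z_p[[W]]$ of the additive group $W$. The affine action preserves the closed powers $J^n$, and translations act trivially on
$$J^n/J^{n+1}=\widehat{\operatorname{Sym}}{}^nW=\mathbb Z_p[[Y^n/S_n]],\qquad Y=\bar G\times\{1,\dots,r\}.$$
As $\bar G$ is torsion-free, it acts freely on $Y^n/S_n$ for $n\ge1$. So $H_1(\bar G,J^n/J^{n+1})=0$, and in the limit $H_1(\bar G,J)=0$. Therefore $H_1(\bar G,\mathbb Z_p[[W]])\to\bar G^{\rm ab}$ is injective.

The fixed point $0$ gives a map $D^{\rm ab}\to H_1(\bar G,\mathbb Z_p[[W]])$. By the injectivity just proved, it has the same kernel as $D^{\rm ab}\to\bar G^{\rm ab}$.

Choose a finite quotient module $\Sigma$ of $W$ in which the stabilizer $S$ of $0$ still lies in $\bar G_2$. Projecting $\mathbb Z_p[\Sigma]$ onto the orbit of $0$ gives a map
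$$H_1(\bar G,\mathbb Z_p[[W]])\to S^{\rm ab}\to\bar G_2^{\rm ab},$$
through which $D^{\rm ab}\to\bar G_2^{\rm ab}$ factors. This proves the claim.

*Step 3: the plus part of the image of $D$ in $G_2^{\rm ab}$ is finitely generated over $\mathbb Z_p$.* By Step 2 and (I), this holds for the image in $\bar G_2^{\rm ab}$. The kernel of $G_2^{\rm ab}\to\bar G_2^{\rm ab}$ is the image of $N$. By Proposition 3.1, it lies in $\iota Z(\mathbb Z_p[G/G_2])$, which is finitely generated over $\mathbb Z_p$.

*Step 4: units give a contradiction.* Let $\psi$ be any odd character of $\operatorname{Gal}(FK_n/F)=\operatorname{Gal}(K_n/\mathbb Q)$. Since $F$ has a complex place, Dirichlet's unit theorem gives a nonzero $\psi$-eigenvector $u\in\mathcal O_{FK_n}^\times\otimes\overline{\mathbb Q}$. Fix an embedding $\overline{\mathbb Q}\subset\overline{\mathbb Q}_p$.

Brumer's theorem [Bru] says that $p$-adic logarithms of algebraic numbers that are linearly independent over $\mathbb Q$ remain so over $\overline{\mathbb Q}$. Hence $\log_vu\ne0$, and the local Kummer class of $u$ is nonzero. It stays nonzero on $D$, because $H^1(\Gamma_n,\overline{\mathbb Q}_p(1))=0$.

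Thus $u$ gives a $\Gamma$-homomorphism $G_2^{\rm ab}\to\overline{\mathbb Q}_p(\chi\psi^{-1})$ that is nonzero on $D$. There are infinitely many characters $\chi\psi^{-1}$, and all are even. This contradicts Step 3. ∎

By Proposition 3.1, $N^{\rm ab}=0$, so $N=1$. This proves Theorem A, given Theorem B.

## 6. Proof of Theorem B

### 6.1. Setup

Identify $\mu_p$ with $\mathbb F_p$ using $\zeta_p$. For a number field $L\supset K$, Tate [Ta, Thm. 6.2] gives an exact sequence
$$0\to\operatorname{Cl}(\mathcal O_L[1/p])\otimes\mu_p\to K_2(\mathcal O_L[1/p])/p\to\bigoplus_{v\mid p}\mu_p.\tag{2}$$
The first map sends $\mathfrak a\otimes\zeta_p$ to $px$, where $x\in K_2(L)$ has tame symbol $\zeta_p^{v(\mathfrak a)}$ at each $v\nmid p$. It commutes with norms, and it is an isomorphism for $L=K$.

Suppose that Theorem B fails. Then some nonzero functional $b$ on $K_2(\mathcal O_K[1/p])/p$ kills all the symbols and transforms by an even character $\theta:(\mathbb Z/p)^\times\to\mathbb F_p^\times$. By (2), we may also view $b$ as a functional on $\operatorname{Cl}(K)$ with odd character $\nu=\theta\omega^{-1}$. In particular $p\ge37$. We have
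$$\nu\ne\omega,\qquad\nu\ne\omega^{-1},\qquad\nu^2\ne1.\tag{3}$$
The first two follow from the theorems of Stickelberger and Herbrand. The third holds because $\mathbb Q(\sqrt{-p})$ has class number less than $p$.

### 6.2. An auxiliary level

Given distinct primes $r_1,\dots,r_s\equiv1\pmod p$ and surjections $\psi_i:(\mathbb Z/r_i)^\times\to\mathbb F_p$, put
$$M=pr_1\cdots r_s,\qquad L=\mathbb Q(\zeta_M),\qquad R=\mathbb F_p[y_1,\dots,y_s]/(y_1^2,\dots,y_s^2).$$
We allow $s=0$. Let $\mathfrak m$ be the maximal ideal of $R$. Define characters $(\mathbb Z/M)^\times\to R^\times$ by
$$\Psi=\prod_i(1+\psi_iy_i),\qquad\varepsilon=(\theta\Psi)^{-1}.$$
Sums over $a$ run through $(\mathbb Z/M)^\times$, and $\sigma_a(\zeta_M)=\zeta_M^a$. Let $c:G_L\to R$ be the Kummer homomorphism of
$$\sum_a\varepsilon(a)\otimes(1-\zeta_M^a)\in R\otimes L^\times.\tag{4}$$

**Lemma 6.1.** *The $r_i$ and $\psi_i$ can be chosen so that:*

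1. *there is a homomorphism $\beta:\operatorname{Cl}(\mathcal O_L[1/p])\to R$ with $\beta\circ\sigma_a=\nu\Psi(a)\beta$ and $\beta\equiv b\circ N_{L/K}\pmod{\mathfrak m}$;*
2. *$c\ne0$ and $\mathfrak m\,c=0$.*

*Proof.* We use the cyclotomic Kolyvagin system for $\theta$. For $n=r_1\cdots r_s$, Mazur and Rubin define Selmer groups
$$\mathrm{Sel}_n\subset H^1(\mathbb Q,\mathbb F_p(\nu^{-1})),\qquad\mathrm{Sel}_n^*\subset H^1(\mathbb Q,\mathbb F_p(\nu\omega))$$
with transverse conditions at the $r_i$. They prove the following [MR, §§4.1, 4.5, 6.1].

* $\dim\mathrm{Sel}_n=1+\dim\mathrm{Sel}^*_n$.
* If both groups have nonzero restriction at a further prime $r\equiv1\pmod p$, then $\dim\mathrm{Sel}^*_{nr}=\dim\mathrm{Sel}^*_n-1$.
* If $\mathrm{Sel}^*_n=0$, the $n$-th class of the system is nonzero modulo $p$. This uses the primitivity of the system, a consequence of the Mazur–Wiles theorem.

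We choose the primes inductively, maintaining two conditions:

* $\psi_i(r_j)=0$ for $i\ne j$;
* there is a cocycle $\beta:G_{\mathbb Q}\to R(\nu\Psi)$ that lifts $b\in H^1(\mathbb Q,\mathbb F_p(\nu))$, is unramified outside $M$, and vanishes on a decomposition group at $p$.

Both hold for $s=0$, as the prime of $K$ above $p$ is principal.

Suppose that $\mathrm{Sel}_n^*\ne0$. Let $W=R(\nu\Psi)\oplus\mathbb F_p\mathbf e$, with $g\mathbf e=\mathbf e+\beta(g)$. Let $E$ be the finite extension of $K$ cut out by $W$ and by all classes in $H^1(\mathbb Z[1/M],W^\vee(1))$. As $G_{\mathbb Q}$-modules, the chief factors of $\operatorname{Gal}(E/K)$ are among $1,\nu,\omega,\omega\nu^{-1}$.

By (3) and parity, $\nu^{-1}$ and $\nu\omega$ are distinct and are not in this list. Chebotarev's theorem therefore gives a prime $r\nmid M$ that splits completely in $E$ and at which both Selmer groups have nonzero restriction.

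Every class in $H^1(\mathbb Z[1/M],W^\vee(1))$ is trivial at $r$. By Poitou–Tate duality, there is then a $W$-valued cocycle $\beta'+\psi\mathbf e$, unramified outside $Mr$ and locally trivial at the primes dividing $M$, with $\psi$ ramified at $r$. Normalize it to vanish on the decomposition group at $p$. The character $\psi$ has conductor $r$, and $\psi(r_i)=0=\psi_i(r)$. The cocycle relation reads
$$\beta'(gh)=\beta'(g)+g\beta'(h)+\psi(h)\beta(g).$$
It follows that $\beta+y(\psi\beta-\beta')$ is a cocycle for the character $\nu\Psi\cdot(1+\psi y)$ over $R[y]/(y^2)$. This completes the inductive step. We stop when $\mathrm{Sel}_n^*=0$.

Restrict $\beta$ to $G_L$, where it is an equivariant homomorphism. If $\tau$ generates tame inertia at $r_i$, then
$$\beta(\tau^{r_i-1})=\sum_{j=0}^{r_i-2}\big(1+j\psi_i(\tau)y_i\big)\beta(\tau)=0.$$
So $\beta|_{G_L}$ is everywhere unramified and is split above $p$. Class field theory gives (1).

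For (2), expand (4) in the monomials of $R$. The coefficient of a monomial that omits $y_i$ vanishes by the norm relation at $r_i$, since $\theta(r_i)=1$ and $\psi_j(r_i)=0$ for $j\ne i$. The coefficient of $y_1\cdots y_s$ is, up to a unit, the Kolyvagin derivative of the cyclotomic unit.

The correction terms of [MR, Appendix A] vanish because $\psi_i(r_j)=0$. So this coefficient is a unit multiple of the restriction to $L$ of the $n$-th class of the Kolyvagin system. That class is nonzero, and restriction is injective since $\nu\ne1$. ∎

The image of $\beta$ is an ideal containing a unit, so $\beta$ is surjective.

The inertia group $(\mathbb Z/p)^\times$ acts on the last term of (2) by $\omega\ne\theta$. So projection to the $\theta$-eigenspace extends $\beta$ to a map
$$\hat\beta:K_2(\mathcal O_L[1/p])\to R,\qquad\hat\beta\circ\sigma_a=\varepsilon(a)^{-1}\hat\beta,\qquad\hat\beta\equiv b\circ N_{L/K}\pmod{\mathfrak m}.$$

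### 6.3. Modular symbols

Let $X=X_1(M)$, with the model over $\mathbb Q$ in which the cusp $0$ is rational. Let $w$ be the Atkin–Lehner involution, and put $H=H_1(X,\mathbb Z_p)$. Write
$$u(t)=\tfrac12\otimes(1-t)(1-t^{-1})\in\mathbb Z_p\otimes\mathbb Q(t)^\times.$$
Then $\{u(\zeta_M^a),u(\zeta_M^{a'})\}$ is the plus part of $\{1-\zeta_M^a,1-\zeta_M^{a'}\}$. We use the following known results, with the conventions of [S3].

**(IV)** There is a map $\varpi:H\to(K_2(\mathcal O_L)\otimes\mathbb Z_p)^+$, due to Busuioc and Sharifi. It is induced by
$$w\{x,x'\}\mapsto\{u(\zeta_M^{d'}),u(\zeta_M^{d})\}$$
for Farey neighbours $x,x'$ whose denominators $d,d'$ are not divisible by $M$. It satisfies $\varpi\circ\langle a\rangle=\sigma_a^{-1}\varpi$.

It kills the images of $T_\ell-1-\ell\langle\ell\rangle$ for $\ell\nmid M$ and of $U_\ell-1$ for $\ell\mid M$ (Fukaya–Kato, Sharifi–Venkatesh, Lecouturier–Wang, Xu; see [S3, Thm. 1]). The norm $N_{L/K}$ carries its image into the image of the corresponding map at level $p$ [LW, Thm. 1.1].

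**(V)** For $\ell\nmid M$, Frobenius $\phi$ satisfies the Eichler–Shimura relation $\phi^2-T_\ell\phi+\ell\langle\ell\rangle=0$ on $H_1(X,\text{cusps};\mathbb Z_p)$. The ordinary part of $H$ has a $G_{\mathbb Q_p}$-stable submodule that is cyclic over the Hecke algebra and has unramified quotient (Ohta [Oh]; recalled for arbitrary tame level in [S3]).

Let $\bar H$ be the largest quotient of $H\otimes R$ on which
$$\langle a\rangle=\varepsilon(a),\qquad T_\ell=1+\ell\varepsilon(\ell),\qquad U_\ell=1.$$
By (IV), $\hat\beta\circ\varpi$ induces an $R$-linear map $f:\bar H\to R$. Since $b$ kills the symbols at level $p$, the norm statement in (IV) gives
$$f(\bar H)\subset\mathfrak m.\tag{5}$$

We will contradict (5). For a prime $\ell\equiv1\pmod M$, consider the cycle
$$z_\ell=(T_\ell-\ell-1)\{0,\infty\}=-\sum_{j=1}^{\ell-1}\{0,j/\ell\}\in H,$$
as in Mazur's winding homomorphism. We compute $f(z_\ell)$ in two ways.

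**Lemma 6.2.** *We have $\varpi(z_\ell)=\pm(\ell-1)\{\ell,u(\zeta_M)\}$. If $\phi\in G_L$ is a Frobenius element above $\ell$, then*
$$f(z_\ell)=\pm\beta(\phi)c(\phi).$$

*Proof.* The operator $w$ commutes with $T_\ell$ and reverses $\{0,\infty\}$. So $z_\ell=w\sum_j\{0,j/\ell\}$.

Join $0$ to $j/\ell$ by a path in the Farey graph whose denominators $1=d_0,d_1,\dots,d_r=\ell$ are prime to $p$. This is possible because the neighbours of a vertex with denominator divisible by $p$ have denominators prime to $p$ and form a connected subgraph. We claim that
$$\sum_j\sum_i\{u(t^{d_i}),u(t^{d_{i+1}})\}=\{\ell,\ u(t^\ell)/u(t)^\ell\}\quad\text{in }K_2(\mathbb Q(t))\otimes\mathbb Z_p.\tag{6}$$
As in [SV], we compare tame symbols.

* Let $\xi\ne1$ be a root of unity. An interior vertex with $\xi^{d_i}=1$ contributes $u(\xi^{d_{i-1}})/u(\xi^{d_{i+1}})=1$, because $d_{i+1}\equiv\pm d_{i-1}\pmod{d_i}$.
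* The last vertex contributes only when $\xi$ has order $\ell$. Since $d_{r-1}\equiv\pm j^{-1}\pmod\ell$, the total there is $\prod_ju(\xi^j)=\ell$.
* At $t=1$, each path gives $\prod_i d_i/d_{i+1}=1/\ell$, for a total of $\ell^{1-\ell}$.
* All other tame symbols on $\mathbb A^1$ are trivial.

The right side has the same tame symbols. By Milnor's exact sequence, the difference lies in $K_2(\mathbb Q)\otimes\mathbb Z_p$. It is zero, because both sides specialize to zero at $t=0$ with respect to the uniformizer $t$. Specializing (6) at $t=\zeta_M$ proves the first assertion.

The element $\frac{\ell-1}p\{\ell,u(\zeta_M)\}$ has tame symbol $\big(\frac{u(\zeta_M)}{\lambda}\big)_p^{\pm1}$ at each $\lambda\mid\ell$, and trivial tame symbol at the other primes not above $p$. Let $\lambda$ be the prime belonging to $\phi$. Writing residue symbols additively, (2) gives
$$\pm f(z_\ell)=\sum_a\beta(\sigma_a\lambda)\Big(\frac{u(\zeta_M)}{\sigma_a\lambda}\Big)_p=\beta(\lambda)\sum_a\theta\Psi(a)\Big(\frac{\sigma_a^{-1}u(\zeta_M)}{\lambda}\Big)_p=\beta(\phi)c(\phi).\qquad∎$$

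The second computation realizes cyclotomic units as extension classes in the relative homology of $X$. For this idea, see the work of Sharifi–Wake described in [S3].

**Lemma 6.3.** *There is a $G_L$-invariant $R$-linear surjection $\mathcal E:\bar H\to R$ that kills $\bar H^+$ and satisfies*
$$\mathcal E\big((\sigma-1)\{0,\infty\}\big)=\pm c(\sigma)\qquad(\sigma\in G_L).$$

*Proof.* By (3), there is a positive integer $k$ prime to $6M$ with $\theta(k)\ne k^2$ in $\mathbb F_p$. Let $g_a=w^*({}_kg_{0,a/M})$, where ${}_kg_{0,a/M}$ is the Siegel unit of [Ka, §1]. This is a unit on $Y_1(M)_L$. Its expansion at $\infty$ is $\pm h_a^{k^2}/h_{ka}$, where
$$h_a=q^{MB_2(\{a/M\})/2}\prod_{n>0,\ n\equiv\pm a\ (M)}(1-q^n).$$
Its leading coefficient at $0$ is $\pm\zeta_M^{ja}(1-\zeta_M^a)^{k^2}/(1-\zeta_M^{ka})$, with $j$ independent of $a$. Put
$$g=\big(k^2-\varepsilon(k)^{-1}\big)^{-1}\sum_a\varepsilon(a)\otimes g_a\in R\otimes\mathcal O(Y_1(M)_L)^\times.$$
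The leading coefficient of $g$ at $\infty$ is trivial. Since $\varepsilon$ is even, its leading coefficient at $0$ is (4).

*The divisor of $g$ is zero.* At a cusp of width $M'$, the order of ${}_kg_{0,a/M}$ depends only on $a$ modulo $M'$. If $M'\ne M$, then $\varepsilon$ sums to zero on the kernel of $(\mathbb Z/M)^\times\to(\mathbb Z/M')^\times$, so the cusp contributes nothing.

At a cusp of width $M$, after multiplying $a$ by a fixed unit, the order is
$$\tfrac M2\big(k^2B_2(a/M)-B_2(\{ka/M\})\big)\equiv ka\Big(\Big\lfloor\frac{ka}M\Big\rfloor+\frac{1-k}2\Big)\pmod p\qquad(0<a<M).$$
So the contribution is a multiple of $\sum_a\lfloor ka/M\rfloor\,\nu\Psi(a)^{-1}$. By Stickelberger's theorem, $\sum_a\lfloor ka/M\rfloor\sigma_a^{-1}$ annihilates $\operatorname{Cl}(L)$. As $\beta$ is surjective, the contribution is zero.

*Definition of $\mathcal E$.* The Kummer torsor of $g$ therefore extends over $X_L$. Its monodromy is the $G_L$-invariant map
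$$\mathcal E:H\to R,\qquad \mathcal E(z)=\frac1{2\pi i}\int_zd\log g.$$
The monodromy along $(\sigma-1)\{0,\infty\}$ is the difference of the Kummer cocycles of the fibres at the two cusps. This is $\pm c(\sigma)$. The $g_a$ have real $q$-expansions, so $\mathcal E$ kills $H^+$.

Work for a moment with coefficients in $\mathbb Z[(\mathbb Z/M)^\times/\pm1]$. The form $\sum_a[a]\,d\log g_a$ is a multiple of the Eisenstein series with $n$-th coefficient $\sum_{d\mid n,\,(d,M)=1}d[d]$. On this series, $\langle a\rangle$, $T_\ell$ and $U_\ell$ act by $[a]$, $1+\ell[\ell]$ and $1$. Hence $\mathcal E$ factors through $\bar H$.

*Surjectivity.* Represent $g$ modulo $\mathfrak m$ by a product $\tilde g$ of powers of the $g_a$. Then $\tilde g=\pm q^n(1+a_1q+\cdots)\in\mathbb Z((q))$, with $a_1\equiv-2\pmod p$. If $\mathcal E\equiv0\pmod{\mathfrak m}$, then $\pm\tilde g$ is the $p$-th power of a modular unit with rational $q$-expansion. That unit has bounded denominators, so it is $p$-integral by Gauss's lemma. This forces $p\mid a_1$, a contradiction. ∎

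**Lemma 6.4.** *The group $G_L$ acts trivially on $\ker\mathcal E$.*

*Proof.* By (V) and Chebotarev's theorem,
$$(\sigma-1)\big(\sigma-\omega\varepsilon(\sigma)\big)=0\quad\text{on }\bar H\qquad(\sigma\in G_{\mathbb Q}).\tag{7}$$
So $G_K$ acts on $\bar H/\mathfrak m\bar H$ through a $p$-group, and each composition factor of this module is $1$ or $\nu^{-1}$. The character $\nu^{-1}$ is odd and ramified at $p$. By Ohta's theorem in (V), it occurs at most once.

By Nakayama's lemma, $\bar H^-$ is a cyclic $R$-module. It surjects onto $R$ under $\mathcal E$, so it is isomorphic to $R$ and $\ker\mathcal E=\bar H^+$. In particular, $\bar H^+$ is $G_L$-stable.

Let $\sigma\in G_L$, and let $\varsigma$ be complex conjugation. Applying (7) to $\sigma$ and to $\varsigma\sigma$ gives $(\sigma-1)^2=0$ and $\sigma^2=1$ on $\bar H^+$. As $p$ is odd, $\sigma=1$ there. ∎

### 6.4. Conclusion

A group is not the union of two proper subgroups. So Lemma 6.1 and Chebotarev's theorem give a prime $\ell\equiv1\pmod M$ and a Frobenius element $\phi\in G_L$ above it with $\beta(\phi)\in R^\times$ and $c(\phi)\ne0$. By Lemma 6.2,
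$$f(z_\ell)\ne0.$$

On the other hand, (V) gives $T_\ell-\ell-1\equiv(1-\phi^{-1})(\phi-1)\pmod p$. Choose $h\in\bar H$ with $\mathcal E(h)=1$. By Lemma 6.3,
$$(\phi-1)\{0,\infty\}\in\pm c(\phi)h+\ker\mathcal E.$$
Lemma 6.4 then gives $z_\ell=\pm c(\phi)(1-\phi^{-1})h$ in $\bar H$. By (5) and Lemma 6.1(2),
$$f(z_\ell)\in c(\phi)\,\mathfrak m=0.$$
This contradiction proves Theorem B, and with it Theorem A. ∎
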